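\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\mC}{\mathbb C}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mN}{\mathbb N}
\newcommand{\mP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cP}{\mathcal P}
\newcommand{\vth}{\vartheta}
\newcommand{\p}{\partial}
\newcommand{\pf}{\noindent\underline{\em Proof:}\quad}

\begin{document}

\begin{center}
{\LARGE Double elliptic determinant and interpolation}\\[3mm]
{\LARGE with multiple points on K3 surfaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We apply the determinant formula for the generating function of the double elliptic integrable system to interpolation with multiple points. Derivatives of this determinant are interpolation determinants for theta functions, and their leading terms reduce to Hermite interpolation in one variable. For a single multiple point on the Atiyah surface we compute the determinant in closed form. This proves Zahariuc's conjecture for every complex elliptic curve. Next, we show that general points with arbitrary multiplicities impose the expected number of conditions on the primitive linear system of a general K3 surface of any genus. This is the primitive case of the De Volder--Laface conjecture. For the $k$-th multiple of the polarization we prove their conjecture whenever the numbers of sections and of conditions differ by at least $3k^2$. We also obtain a family of cases of the Segre--Harbourne--Gimigliano--Hirschowitz conjecture with unbounded multiplicities, and an interpolation theorem for abelian varieties of any dimension.
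\end{abstract}

\tableofcontents

\subsection*{List of main notations:}

{\small
$\imath=\sqrt{-1}$, \ $q=e^{2\pi\imath\tau}$, \ $\mN=\{0,1,2,\dots\}$;

$m_1,\dots,m_r$ -- multiplicities of the points; $M$ -- the total number of conditions;

$\cP_M$ -- polynomials in one variable of degree less than $M$;

$s_\Xi(z,y)$ -- the theta average (\ref{avg}) of a function $\Xi$;

$\cW$ -- the interpolation determinant (\ref{W}); $W_m$ -- its value for one point of multiplicity $m$;

$\cA$ -- the open Atiyah surface (\ref{At}); $U_\ell$ -- sections on $\cA$ of degree at most $\ell$ along the fibres;

$\vth,\wp,\Delta$ -- the odd theta function, the Weierstrass function and the discriminant (Appendix A).

All varieties are defined over $\mC$.
}

\section{Introduction and summary}

\subsection{Brief review}

Let $L$ be a line bundle on a smooth projective surface $X$, and let $p_1,\dots,p_r$ be general points. Vanishing to order $m$ at a point amounts to $m(m+1)/2$ linear conditions on a section. One therefore expects that
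\begin{equation}\label{exp}
h^0\big(X,L\otimes I_{p_1}^{m_1}\cdots I_{p_r}^{m_r}\big)=\max\{0,\,h^0(X,L)-M\}\,,\qquad
M=\sum_{i=1}^r\frac{m_i(m_i+1)}2\,.
\end{equation}
The interpolation problem is to decide when (\ref{exp}) holds. For the plane the answer is predicted by the Segre--Harbourne--Gimigliano--Hirschowitz (SHGH) conjecture, see \cite{Ci}. It is known for $r\le9$, for multiplicities at most $11$ \cite{DJ}, and for equal multiplicities when these are at most $42$ \cite{Du} or $r$ is a square \cite{Ev}. On any surface, (\ref{exp}) holds for sufficiently high powers of an ample bundle once a bound on the multiplicities is fixed \cite{AH}. The difficulty lies in multiplicities which are unequal and unbounded.

De Volder and Laface \cite{DL1} stated the analogous conjecture for a very general K3 surface with primitive polarization $L$, $L^2=2g-2$. It asserts that (\ref{exp}) holds for all the bundles $L^k$, with two exceptions for each $k\ge2$: one point of multiplicity $2k$ when $g=3$, and two points of multiplicity $k$ when $g=2$. Partial results concern equal multiplicities at $4^u9^w$ points \cite{DL2} and multiplicities at most $4$ on quartics \cite{Hu}. To our knowledge the conjecture has remained open even for $k=1$.

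Zahariuc \cite{Za} approached such questions by specialization to elliptic surfaces. This leads to the Atiyah surface, the projectivization of the non-split extension of $\cO_E$ by $\cO_E$ on an elliptic curve $E$. The relevant linear systems are $|F+\ell E_\infty|$, where $F$ is a fibre of the ruling and $E_\infty$ is the distinguished section. He observed that (\ref{exp}) for one multiple point on these systems implies (\ref{exp}) for any number of points, as well as results on other surfaces. He conjectured that the one-point statement is true in characteristic zero, and proved that it fails in every positive characteristic.

Our tool comes from integrable systems. Grekov and Zotov \cite{GZ} wrote the generating function of the double elliptic Hamiltonians of Koroteev and Shakirov \cite{KS} as a determinant. They start from a matrix $\Xi_j(x_i)$ whose determinant is of Vandermonde type, and apply a theta series of shifts in each variable $x_i$ separately. By multilinearity the result is a theta-weighted sum of shifted Vandermonde functions. We read the position and the momentum of a particle as the two coordinates of a point on a surface. The determinant then tests whether some curve passes through the given points, and its derivatives test multiple points. Commutativity of the Hamiltonians is not used.

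The theta averages which appear here are the familiar equations of the spectral curves of the elliptic Calogero--Moser system \cite{TV,DP} and of the double elliptic system \cite{BH}. Selecting a dominant term of an interpolation determinant is a standard device, see \cite{Du,Dr}, and a related degeneration of abelian varieties was used in \cite{DHS}.

\subsection{Outline of the paper and summary of results}

In \textbf{Section 2} we expand the interpolation determinant of an arbitrary union of monomial schemes and find its leading term as $q\to0$.

In \textbf{Section 3} we treat the Atiyah surface. The determinant of one point of multiplicity $m$ is
\begin{equation}
W_m(z)=c_m\,\Delta(\tau)^{e}\,\wp'(z)^{\mu}\,\vth(z)^{m(m+1)/2}\,,\qquad c_m\neq0\,,
\end{equation}
with explicit exponents $e,\mu$. Zahariuc's conjecture follows for every elliptic curve (Theorem \ref{thZ}).

In \textbf{Section 4} we obtain the main statement (Theorem \ref{thK3}). On a general K3 surface of any genus $g\geq2$, for all $r$ and all $m_i$,
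\begin{equation}\label{main}
h^0\big(X,L\otimes I_{p_1}^{m_1}\cdots I_{p_r}^{m_r}\big)=\max\{0,\,g+1-M\}\,.
\end{equation}
The multiple points may be replaced by punctual schemes of any type in general position. We also prove the SHGH conjecture for plane curves of degree $d$ when $m_1+\dots+m_9=3d-1$, with no restriction on the other points.

In \textbf{Section 5} we prove (\ref{exp}) for $L^k$ on a very general K3 surface whenever $|h^0(L^k)-M|\ge3k^2$. Here $h^0(L^k)=k^2(g-1)+2$. For $k\ge2$ the remaining range of the De Volder--Laface conjecture is not settled in this paper.

In \textbf{Section 6} we prove the analogue of (\ref{main}) for general abelian varieties of type $(1,\dots,1,M)$ in every dimension. The appendices contain facts on elliptic functions and a small example.

\section{Interpolation determinant as a pairing}

\subsection{Theta averages}

Let $\Gamma\subset\mathbb R^h$ be a translate of $\mZ^h$, let $\epsilon_n$ ($n\in\Gamma$) be constants of modulus one, and let $\eta\in\mC^h$. For an entire function $\Xi$ of one variable put
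\begin{equation}\label{avg}
s_\Xi(z,y)=\sum_{n\in\Gamma}\epsilon_n\,e^{\pi\imath\tau|n|^2+2\pi\imath\,n\cdot z}\;\Xi(y+n\cdot\eta)\,,\qquad z\in\mC^h,\quad y\in\mC\,.
\end{equation}
The function $\Xi$ runs over an $M$-dimensional space $V$ with basis $\Xi_1,\dots,\Xi_M$. There are two cases.

\emph{Rational case:} $h=1$, $\eta=2\pi\imath$, $V=\cP_M$ and $\Xi_j(x)=x^{j-1}$.

\emph{Elliptic case:} $\eta$ is real, the numbers $1,\eta_1,\dots,\eta_h$ are linearly independent over $\mathbb Q$, and
\begin{equation}\label{Xi}
\Xi_j(x)=\sum_{l\equiv j\ ({\rm mod}\,M)}e^{\pi\imath\sigma l^2/M+2\pi\imath lx}\,,\qquad {\rm Im}\,\sigma>0\,.
\end{equation}
These form a basis of sections of a line bundle of degree $M$ on $\mC/(\mZ+\sigma\mZ)$.

In both cases every derivative of $\Xi$ at $y+n\cdot\eta$ grows at most polynomially in $n$. We need the confluent form of the Vandermonde property.

\medskip
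\noindent{\bf (H)} Let $x_\alpha$ be distinct points (distinct modulo $\mZ+\sigma\mZ$ in the elliptic case), and let $\sum\rho_\alpha=M$. Then the functionals $\Xi\mapsto\Xi^{(a)}(x_\alpha)$, $0\le a<\rho_\alpha$, form a basis of $V^*$. The only exception is in the elliptic case, when $\sum\rho_\alpha x_\alpha$ takes one particular value modulo $\mZ+\sigma\mZ$.
\medskip

\noindent This is Hermite interpolation in the first case and Abel's theorem in the second.

For linear functionals $\phi_1,\dots,\phi_M$ on $V$, multilinearity gives the pairing formula
\begin{equation}\label{pair}
\det\big(\phi_i(\Xi_j)\big)=(\phi_1\otimes\dots\otimes\phi_M)\,\det\big(\Xi_j(x_i)\big)\,,
\end{equation}
where $\phi_i$ acts on the variable $x_i$. For example, in the rational case
\begin{equation}\label{dell}
\det\big(s_{\Xi_j}(z_i,y_i)\big)=\sum_{n_1,\dots,n_M\in\Gamma}\ \prod_i\epsilon_{n_i}q^{n_i^2/2}e^{2\pi\imath n_iz_i}\ \prod_{i<j}\big(y_j-y_i+\eta(n_j-n_i)\big)\,.
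\end{equation}
Up to normalization this is the classical form of the determinant formula of \cite[Section 2]{GZ}, with positions $y_i$ and momenta $z_i$.

\subsection{Expansion for monomial schemes}

A \emph{staircase} is a finite subset $D\subset\mN^h\times\mN$ which is closed under decreasing any coordinate. Given local coordinates $(z,y)$ at a point, it defines a monomial scheme of length $|D|$. A function vanishes on this scheme if its derivatives $\p_z^b\p_y^a$, $(b,a)\in D$, vanish at the point. On a surface, a point of multiplicity $m$ corresponds to $D=\{a+b<m\}$.

Take staircases $D_1,\dots,D_r$ with $\sum|D_i|=M$ and points $(z_i,y_i)$. The interpolation determinant is
\begin{equation}\label{W}
\cW=\det\Big(\p_z^b\p_y^a\,s_{\Xi_j}(z_i,y_i)\Big)\,,
\end{equation}
with rows labelled by $i$ and $(b,a)\in D_i$, and columns labelled by $j$. Introduce the layers $D_{i,a}=\{b:(b,a)\in D_i\}$. They satisfy $D_{i,a+1}\subset D_{i,a}$.

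\begin{lemma}\label{lexp}
One has the absolutely convergent expansion
\begin{equation}\label{CB}
\cW=\sum_S A(S)\,B(S)\prod_{i,a}\ \prod_{n\in S_{i,a}}\epsilon_n\,e^{\pi\imath\tau|n|^2+2\pi\imath\,n\cdot z_i}
\end{equation}
over all families of subsets $S_{i,a}\subset\Gamma$ with $|S_{i,a}|=|D_{i,a}|$. Here
\begin{equation}
A(S)=\prod_{i,a}\det\big((2\pi\imath n)^b\big)_{b\in D_{i,a},\,n\in S_{i,a}}\,,\qquad
B(S)=\det\big(\Xi_j^{(a)}(y_i+n\cdot\eta)\big)\,,
\end{equation}
and the rows of the last matrix are labelled by $(i,a,n)$ with $n\in S_{i,a}$.
\end{lemma}

\pf
The row $(i,b,a)$ of (\ref{W}) is the sum over $n$ of the rows $\big(\Xi_j^{(a)}(y_i+n\cdot\eta)\big)_j$ with coefficients $(2\pi\imath n)^b\epsilon_ne^{\pi\imath\tau|n|^2+2\pi\imath n\cdot z_i}$. Expand the determinant in every row. A term vanishes if two rows with the same $(i,a)$ carry the same $n$. Collecting the other terms according to the sets $S_{i,a}$ gives $A(S)$. Since $A$ and $B$ grow polynomially, the series converges absolutely. $\blacksquare$

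\subsection{The leading term}

\begin{theorem}\label{thlead}
Choose $c_i\in\mathbb R^h$ so that for each $i$ the distances $|n-c_i|$, $n\in\Gamma$, are pairwise different. Let $y_1,\dots,y_r$ be general, and put $\tau=\imath T$, $z_i=-\tau c_i$. Then $\cW\neq0$ for all sufficiently large $T$.
\end{theorem}

\pf
Up to a common nonzero factor and a phase independent of $T$, the term $S$ in (\ref{CB}) equals
\begin{equation}
A(S)B(S)\,e^{-\pi T\,C(S)}\,,\qquad C(S)=\sum_{i,a}\ \sum_{n\in S_{i,a}}|n-c_i|^2\,.
\end{equation}
The coefficients $A(S)$, $B(S)$ do not depend on $T$.

Fix $i$ and order $\Gamma$ by the distance to $c_i$. The vectors $v_n=(n^b)_{b\in D_{i,a}}$ span $\mC^{D_{i,a}}$, because no nonzero polynomial vanishes on $\Gamma$. Let $G_{i,a}$ be the set of those $n$ for which $v_n$ is not in the span of the preceding vectors. It labels a basis. The $l$-th element of any other basis comes no earlier than the $l$-th element of $G_{i,a}$. Hence $G=(G_{i,a})$ is the unique minimizer of $C(S)$ among the families with $A(S)\neq0$.

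A linear relation among the vectors for $D_{i,a}$ remains true for the smaller set $D_{i,a+1}$. Therefore $G_{i,a+1}\subset G_{i,a}$. So there are integers $\rho_i(n)\ge0$ such that $n\in G_{i,a}$ exactly when $a<\rho_i(n)$. Thus $B(G)$ is the determinant of the functionals in (H) for the nodes $y_i+n\cdot\eta$ with multiplicities $\rho_i(n)$. For general $y_i$ these nodes are distinct and the exceptional value of their sum is avoided. Hence $B(G)\ne0$.

By dominated convergence the term $G$ is the leading one as $T\to\infty$. $\blacksquare$

\subsection{Schemes of arbitrary type}

Let $V$ now be any finite-dimensional space of sections of a line bundle on a smooth irreducible variety $X$ of dimension $d$. A finite subscheme $Z$ has \emph{maximal rank} on $V$ if the restriction of sections from $V$ to $Z$ is injective or surjective. For a union of multiple points and $V=H^0(L)$ this is (\ref{exp}).

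A \emph{type} is an ideal of finite colength in $\mC\{x_1,\dots,x_d\}$. A point of $X$ with local coordinates turns it into a subscheme, which depends only on a finite jet of the coordinates. Disjoint unions of $r$ schemes of given types therefore form an irreducible family, and maximal rank is an open condition in it.

\begin{lemma}\label{ltype}
Suppose that for every collection of staircases of total size $\dim V$ some union of the corresponding monomial schemes has maximal rank on $V$. Then a general union of schemes of any prescribed types has maximal rank on $V$.
\end{lemma}

\pf
By adding or removing corners, any collection of staircases can be enlarged or reduced to total size $\dim V$. Surjectivity passes to subschemes, and injectivity passes to larger schemes. This settles monomial types. An arbitrary ideal of finite colength has a monomial initial ideal, which is its flat limit under a one-parameter group of rescalings of the coordinates. The members of this family near the limit have the given type, and they have maximal rank by openness. $\blacksquare$

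\medskip
Only finitely many collections occur in the hypothesis of the Lemma.

\section{The Atiyah surface}

\subsection{Sections as theta averages}

Let $E=\mC/(\mZ+\tau\mZ)$. The complement of $E_\infty$ in the Atiyah surface is
\begin{equation}\label{At}
\cA=\mC^2\big/\big\langle(1,0),\,(\tau,2\pi\imath)\big\rangle\ \longrightarrow\ E\,,\qquad (z,y)\mapsto z\,.
\end{equation}
This is a nontrivial $\cO_E$-torsor. As $h^1(\cO_E)=1$, every nontrivial $\cO_E$-torsor is isomorphic to it after rescaling $y$.

Fix a line bundle of degree $k\geq1$ on $E$. The choice is immaterial, since translations of $E$ lift to $\cA$. Let $U_\ell$ be the space of sections of its pullback to $\cA$ which are polynomials of degree at most $\ell$ in $y$. Filtering by the degree gives $\dim U_\ell=k(\ell+1)$.

In this Section $k=1$, so that $U_\ell$ defines the system $|F+\ell E_\infty|$. The rational case of (\ref{avg}), with the coefficients of $\vth$, reads
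\begin{equation}\label{sH}
s_H(z,y)=H(y+\p_z)\,\vth(z)\,,\qquad H\in\cP_{\ell+1}\,.
\end{equation}
Shifting the summation index gives
$$
s_H(z+1,y)=-s_H(z,y)\,,\qquad s_H(z+\tau,y+2\pi\imath)=-q^{-1/2}e^{-2\pi\imath z}s_H(z,y)\,.
$$
Moreover $s_H$ and $H$ have the same degree in $y$. Hence $H\mapsto s_H$ is an isomorphism $\cP_{\ell+1}\to U_\ell$.

\subsection{Product formula for one multiple point}

Let $M=m(m+1)/2$. For a holomorphic function $f$ define
\begin{equation}\label{Wm}
W_m[f](z)=\det\Big(\p_z^b\p_y^a\,(y+\p_z)^jf(z)\Big)_{a+b<m,\ \ 0\le j<M}\,.
\end{equation}
It does not depend on $y$, because translations act on $\cP_M$ with determinant one. At $y=0$ the entries are $\frac{j!}{(j-a)!}f^{(j-a+b)}(z)$, or zero if $j<a$. So $W_m[f]$ is a polynomial of degree $M$ in $f$ and its derivatives. The total order of derivatives in each of its monomials is
$$
w=\sum j+\sum(b-a)=\binom M2\,.
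$$
We write $W_m=W_m[\vth]$.

\begin{lemma}\label{linv}
If $\varphi$ is a polynomial of degree at most two, then $W_m[e^\varphi f]=e^{M\varphi}W_m[f]$.
\end{lemma}

\pf
Put $\alpha=\varphi''/2$. For $H(y)=e^{uy}$ we have $H(y+\p_z)f=e^{uy}f(z+u)$. Also $\varphi(z+u)=\varphi(z)+u\varphi'(z)+\alpha u^2$. Expanding in $u$ we get, for every polynomial $H$,
$$
H(y+\p_z)\big(e^\varphi f\big)=e^{\varphi(z)}\,\Big[\tilde H(y'+\p_z)f\Big]_{y'=y+\varphi'(z)}\,,\qquad \tilde H=e^{\alpha\p_y^2}H\,.
$$
The map $H\mapsto\tilde H$ is unipotent on $\cP_M$. The shear $y'=y+\varphi'(z)$ acts on jets of order $m-1$ with determinant one. Multiplication by $e^\varphi$ acts on these jets with determinant $e^{M\varphi}$. $\blacksquare$

\begin{theorem}\label{thprod}
Let $J=\lceil m/2\rceil$, and put
\begin{equation}\label{emu}
\mu=\binom{\lfloor m/2\rfloor+1}{2}\,,\qquad e=\big(J+(-1)^m\big)\binom{J+1}3\,.
\end{equation}
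There is a constant $c_m\neq0$, independent of $z$ and $\tau$, such that
\begin{equation}\label{prod}
W_m(z)=c_m\,\Delta(\tau)^e\,\wp'(z)^\mu\,\vth(z)^M\,.
\end{equation}
\end{theorem}

\pf
The ratio $W_m[f]/f^M$ is a polynomial in the derivatives of $\log f$. By Lemma \ref{linv} it does not contain the first and the second derivative. Since $(\log\vth)'''=-\wp'$, the function
$$
P=W_m/\vth^M
$$
is a polynomial of weight $w$ in $\wp',\wp'',\dots$, where $\wp^{(l)}$ has weight $l+2$. Thus $P$ is elliptic in $z$, has poles only at the lattice points, and is modular of weight $w$. Its Laurent coefficient of $z^s$ at the origin is modular of weight $w+s$. Its Taylor coefficients of order $s$ at the three half-periods are permuted transitively by ${\rm SL}_2(\mZ)$, with the same weight.

We estimate these coefficients as $q\to0$. The functions $\vth(z)$ and $\vth(z+\frac12)$ are theta series over $\Gamma=\mZ+\frac12$. Up to exponentials of linear functions, which do not affect $P$, the functions $\vth(z+\frac\tau2)$ and $\vth(z+\frac{1+\tau}2)$ are theta series over $\Gamma=\mZ$. Let $f$ be one of these four series and apply Lemma \ref{lexp}. The sets $S_a$ have sizes $m,m-1,\dots,1$. The leading coefficient of $f$ in $q$ has no zeros on the circle $|z|=1/4$. On this circle, therefore,
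\begin{equation}
W_m[f]/f^M=O(q^{e_\Gamma})\,,\qquad e_\Gamma=\sum_{s=1}^m(\gamma_1+\dots+\gamma_s)\,,
\end{equation}
where $\gamma_1\le\gamma_2\le\dots$ are the numbers $\frac12(n^2-\min_\Gamma n^2)$, $n\in\Gamma$. The elementary summation in Appendix A gives
\begin{equation}\label{sums}
e_{\mZ+1/2}=e\,,\qquad e_{\mZ}=e+\frac\mu2\,,\qquad w=12e+3\mu\,.
\end{equation}
By Cauchy's formula the same estimates hold for the Laurent and Taylor coefficients.

A nonzero modular form of level one and weight $\kappa$ vanishes at $q=0$ to order at most $\kappa/12$. The coefficient of $z^s$ at the origin has weight $12e+3\mu+s$ and order at least $e$. So it vanishes for $s<-3\mu$, and for $s=-3\mu$ it is a constant multiple of $\Delta^e$.

Next take the product of the three Taylor coefficients of order $s$ at the half-periods. It is a form of level one and weight $36e+9\mu+3s$, and its order is at least $3e+\mu$. Hence it vanishes for $s<\mu$. Then one factor vanishes identically, and by transitivity all three do.

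Consequently $P/\wp'^{\,\mu}$ has no poles and is constant in $z$. The leading Laurent coefficient shows that it equals $c_m\Delta^e$. Finally, $W_m$ is not identically zero by Theorem \ref{thlead}, so $c_m\ne0$. $\blacksquare$

\subsection{Any number of points}

\begin{theorem}[Zahariuc's conjecture]\label{thZ}
Let $E$ be any elliptic curve, and let $m_1,\dots,m_r\geq1$ and $\ell\ge0$ be arbitrary. Suppose that $2z_i\notin\mZ+\tau\mZ$ for all $i$ and that $y_1,\dots,y_r$ are general. Then the union of the points $(z_i,y_i)$ with multiplicities $m_i$ has maximal rank on $U_\ell$. In particular, (\ref{exp}) holds for $|F+\ell E_\infty|$.
\end{theorem}

\pf
Put $M_i=m_i(m_i+1)/2$ and $M=\sum M_i$. The spaces $U_\ell$ are nested, so it suffices to prove bijectivity on $U_{M-1}$, that is, $\cW\neq0$.

Let $\psi_{i,b,a}(H)=\p_z^b\p_y^as_H(z_i,0)$. The row $(i,b,a)$ of (\ref{W}) is this functional applied to $H(y_i+\cdot)$. By (\ref{pair}), $\cW$ is obtained by applying $\bigotimes\psi_{i,b,a}$ to the Vandermonde polynomial in the $M$ quantities $y_i+\xi_{i,b,a}$. Each functional acts on its own variable $\xi_{i,b,a}$.

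Put $y_i=Ru_i$ with distinct $u_i$. The highest coefficient in $R$ of that polynomial is $\prod_{i<j}(u_j-u_i)^{M_iM_j}$ times the product of the Vandermonde polynomials of the $r$ groups of variables. Using (\ref{pair}) in each group, we find that the corresponding coefficient of $\cW$ is
\begin{equation}
\prod_{i<j}(u_j-u_i)^{M_iM_j}\ \prod_iW_{m_i}(z_i)\,.
\end{equation}
It is nonzero by Theorem \ref{thprod}. $\blacksquare$

\section{K3 surfaces and the plane}

\subsection{Specialization to an elliptic fibre}

The idea of this specialization is due to Zahariuc \cite{Za}. We prove a version which covers arbitrary schemes and any degree on the fibre.

Let $\cX$ be a smooth proper family of surfaces $X_t$ over a disc, with a line bundle $\cL$. Assume the following.
\begin{itemize}
\item[(i)] There is an elliptic fibration $\pi:X_0\to\mP^1$, and $\cL$ has degree $k\geq1$ on its fibres.
\item[(ii)] $R^1\pi_*\cL=0$ and $\pi_*\cL=\bigoplus_{j=1}^k\cO(a_j)$ with $0\le\ell'\le a_j\le\ell$.
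\item[(iii)] $E$ is a smooth fibre of $\pi$ which does not deform to first order in the family.
\end{itemize}
By (ii) the higher cohomology of $\cL$ on $X_0$ vanishes. So $h^0(X_t,\cL)$ is constant near $t=0$, and sections on $X_0$ extend to $\cX$ after shrinking the disc.

The normal bundle $N$ of $E$ in $\cX$ is an extension of $\cO_E$ by $\cO_E$, and it is non-split by (iii). Therefore the surface $\{dt=1\}\subset N$ is the Atiyah surface $\cA$. Near a point of $E$ choose coordinates $(z,u,t)$ on $\cX$ with $E=\{u=t=0\}$, and trivialize $\cL$. Then $z$ and $y=du$ are coordinates on $\cA$. For small $t\ne0$ the map
\begin{equation}\label{zoom}
(z,y)\mapsto(z,ty,t)
\end{equation}
embeds a bounded part of this chart of $\cA$ in $X_t$. Given a finite subscheme $Z\subset\cA$, choose one chart for each point of $E$ below $Z$. We obtain a subscheme $Z_t\subset X_t$ with the same types as $Z$.

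\begin{lemma}\label{lspec}
Let $t\neq0$ be small, and define $U_j$ using $\cL|_E$.

a) If the restriction to $Z$ is surjective on $U_{\ell'}$, then the restriction to $Z_t$ is surjective on $H^0(X_t,\cL)$.

b) If the restriction to $Z$ is injective on $U_\ell$, then the restriction to $Z_t$ is injective on $H^0(X_t,\cL)$.
\end{lemma}

\pf
Let $I$ be the ideal of $E$ in $\cX$. Setting $t=1$ identifies $H^0(E,\cL\otimes I^j/I^{j+1})$ with $U_j$. Multiplication by $t$ becomes the inclusion $U_{j-1}\subset U_j$, where $U_{-1}=0$. A section $s$ of $I^j\cL$ has an initial form $\bar s\in U_j$, and locally uniformly
\begin{equation}\label{lim}
\lim_{t\to0}t^{-j}s(z,ty,t)=\bar s(z,y)\,.
\end{equation}
The coefficient of $y^j$ in $\bar s$ is the coefficient of $u^j$ in $s|_{X_0}$.

a) We show by induction on $j\le\ell'$ that every $v\in U_j$ is the initial form of a section of $I^j\cL$. By (ii) there is a section on $X_0$ which vanishes to order at least $j$ along $E$ and whose coefficient of $u^j$ is the leading coefficient of $v$. Extend it to a section $s$ on $\cX$.

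Suppose that $s$ has order $i<j$ along $E$. Then its initial form has no $y^i$ term, so it lies in $U_{i-1}$. By induction we can subtract a section $ts'$ and raise the order, without changing $s|_{X_0}$. After finitely many steps $s$ is a section of $I^j\cL$ with $\bar s-v\in U_{j-1}$. One more correction of the same kind gives $\bar s=v$. Now a) follows from (\ref{lim}) with $j=\ell'$, since surjectivity is an open condition.

b) The matrix of the restriction to $Z_t$ is holomorphic in $t$. If b) fails, all its maximal minors vanish identically. Then there is a section $s$ on $\cX$ which vanishes on $Z_t$ for all small $t\ne0$. Dividing by a power of $t$, we may assume that $s|_{X_0}\ne0$. By (ii), $s|_{X_0}$ has order at most $\ell$ along $E$. Hence $s$ has some order $j\le\ell$. By (\ref{lim}) its nonzero initial form $\bar s\in U_j\subset U_\ell$ vanishes on $Z$, a contradiction. $\blacksquare$

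\subsection{The primitive linear system of a K3 surface}

We use two standard facts \cite{Huy}. The moduli space of primitively polarized K3 surfaces of genus $g$ is irreducible. The local deformation space of a K3 surface with a nontrivial line bundle $L$ is smooth, its tangent space is $\{\kappa\in H^1(T_X):\kappa\cup c_1(L)=0\}$, and its very general member has Picard number one.

Let $X_0$ be a general Weierstrass elliptic K3 surface with section $S$ and fibre $F$. Its fibres are irreducible and the $j$-invariant is not constant. The class $L=S+gF$ is primitive, nef, and has $L^2=2g-2$. For $k\geq1$ we have $R^1\pi_*L^k=0$ and \cite[Lecture II]{Mi}
\begin{equation}\label{push}
\pi_*L^k=\cO(kg)\oplus\bigoplus_{j=2}^k\cO(kg-2j)\,.
\end{equation}
The classes of $L$ and $F$ are linearly independent, and the pairing $H^1(T_{X_0})\times H^{1,1}\to H^2(\cO_{X_0})$ is perfect. So there is a $\kappa$ with $\kappa\cup c_1(L)=0$ and $\kappa\cup c_1(F)\neq0$. Take a one-parameter deformation of $(X_0,L)$ in the direction $\kappa$. The bundle $\cO(F)$ does not extend to first order, so (iii) holds for every smooth fibre. In particular, we may choose $E$ with $\tau=\imath T$ and $T$ as large as we like.

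A maximal rank statement for $L^k$ on one surface $X_t$ of this family persists on its small deformations. These include surfaces of Picard number one, on which $L$ is ample. The statement is Zariski open on the moduli space, so it then holds for the general polarized K3 surface of genus $g$.

\begin{theorem}\label{thK3}
Let $(X,L)$ be a general primitively polarized K3 surface of genus $g\ge2$. A general union of punctual schemes of any prescribed types has maximal rank on $H^0(X,L)$. In particular, (\ref{main}) holds for all $r$ and all $m_1,\dots,m_r$.
\end{theorem}

\pf
Take a collection of staircases of total size $g+1$. By Theorem \ref{thlead}, for large $T$ there is a corresponding scheme $Z\subset\cA$ for which the restriction of $U_g$ to $Z$ is bijective. Its points are distinct, since otherwise $\cW$ would have two proportional rows. By (\ref{push}), Lemma \ref{lspec} applies with $k=1$ and $\ell=\ell'=g$. So the restriction of $H^0(X_t,L)$ to $Z_t$ is bijective.

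The same then holds on a general $(X,L)$, simultaneously for the finitely many collections of staircases. Lemma \ref{ltype} completes the proof. $\blacksquare$

\subsection{Plane curves}

\begin{theorem}\label{thplane}
Let $r\ge9$, and let $d,m_1,\dots,m_r\ge0$ satisfy $m_1+\dots+m_9=3d-1$. The forms of degree $d$ on $\mP^2$ with multiplicities at least $m_i$ at $r$ general points form a space of dimension
\begin{equation}
\max\Big\{0,\ \binom{d+2}2-\sum_{i=1}^r\binom{m_i+1}2\Big\}\,.
\end{equation}
Thus the SHGH conjecture holds for these systems.
\end{theorem}

\pf
Let $X_0$ be the blow-up of the nine base points $p_1,\dots,p_9$ of a general pencil of cubics. It is an elliptic surface with irreducible fibres of class $F=-K$. Let $L$ be the class of degree $d$ with multiplicities $m_1,\dots,m_9$. Then $L\cdot F=1$, so $L^2=2n-1$ for an integer $n$, and
$$
\chi(L)=n+1=\binom{d+2}2-\sum_{i=1}^9\binom{m_i+1}2\,.
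$$
The class $S=L-nF$ has $S^2=-1$ and $S\cdot F=1$. By Riemann--Roch it is effective, so it is a section plus some fibres. Sections have square $-1$, hence $S$ is a section. Therefore $\pi_*L=\cO(n)$ and $R^1\pi_*L=0$. If $n<0$ there are no sections, and we are done by semicontinuity.

Let $n\ge0$. Define $X_t$ by moving $p_9$ with velocity $v\ne0$. Choose a smooth cubic $E=\{C=0\}$ of the pencil which is not tangent to $v$ at $p_9$. A first order deformation of $E$ would be a cubic $C+tC'$ through $p_1,\dots,p_8$ and $p_9+tv$. Since $C'$ vanishes at $p_1,\dots,p_8$, it also vanishes at $p_9$. This forces $dC(v)=0$, contrary to the choice of $E$. So (iii) holds.

Apply Theorem \ref{thZ} to the multiplicities $m_{10},\dots,m_r$, and then Lemma \ref{lspec} with $\ell=\ell'=n$. General points of $X_t$ with these multiplicities have maximal rank on the $(n+1)$-dimensional space $H^0(X_t,L)$. They lie off the exceptional curves, and semicontinuity finishes the proof. $\blacksquare$

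\section{Multiples of the polarization}

For a bundle of degree $k$ on $E$, the space $U_\ell$ consists of the functions
\begin{equation}\label{sk}
s(z,y)=\sum_{n\in\mZ}q^{n^2/2k}\,e^{2\pi\imath nz}\,H_{n\,{\rm mod}\,k}\Big(y+\frac{2\pi\imath n}k\Big)\,,\qquad H_\beta\in\cP_{\ell+1}\,,\quad\beta\in\mZ/k\,.
\end{equation}
Indeed, they are periodic in $z$, the shift by $(\tau,2\pi\imath)$ multiplies them by $q^{-k/2}e^{-2\pi\imath kz}$, and they form a space of dimension $k(\ell+1)$. The leading term of the determinant now splits into $k$ Hermite problems. We use the freedom in the centres $c_i$ to make their sizes nearly equal.

\begin{lemma}\label{lbal}
Let $m_1,\dots,m_r$ be given, and let $\tau=\imath T$ with $T$ large. There is a union $Z\subset\cA$ of points with these multiplicities such that the restriction of $U_\ell$ to $Z$ is injective for $\ell+1\le M/k-2k+1$ and surjective for $\ell+1\ge M/k+2k-1$.
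\end{lemma}

\pf
Take $c_i=\frac{t_i}2+\frac14$ with $t_i\in\mZ$, and $z_i=-\tau c_i/k$. The $s$ integers nearest to $c_i$ are those with
\begin{equation}\label{near}
\Big\lfloor\frac{t_i-s}2\Big\rfloor<n\le\Big\lfloor\frac{t_i+s}2\Big\rfloor\,.
\end{equation}
Let $\rho_i(n)$ be the number of $s\in\{1,\dots,m_i\}$ for which (\ref{near}) holds. Put
$$
\lambda_\beta=\sum_i\ \sum_{n\equiv\beta\ ({\rm mod}\,k)}\rho_i(n)\,,\qquad \sum_\beta\lambda_\beta=M\,.
$$
Consider the $M$-dimensional space of functions (\ref{sk}) with $H_\beta\in\cP_{\lambda_\beta}$. Lemma \ref{lexp} used only multilinearity, so it applies to this space with $\tau/k$ in place of $\tau$. As in Theorem \ref{thlead}, the leading term is given by the sets (\ref{near}). Its coefficient $B$ is a product of $k$ Hermite determinants of sizes $\lambda_\beta$, which are nonzero for general $y_i$. So the restriction of this space to $Z$ is bijective.

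The space contains $U_\ell$ if $\ell+1\le\min\lambda_\beta$, and it is contained in $U_\ell$ if $\ell+1\ge\max\lambda_\beta$. It remains to choose the $t_i$ so that $\max\lambda_\beta-\min\lambda_\beta\le2k-1$.

Let $\nu_\beta(a,m)$ be the number of integers $j$ with $a\le j<a+m$ and $\lfloor j/2\rfloor\equiv\beta$ modulo $k$. By (\ref{near}),
\begin{equation}\label{diff}
\lambda_{\beta+1}-\lambda_\beta=\sum_i\Big(\nu_\beta(t_i-m_i,\,m_i)-\nu_\beta(t_i+1,\,m_i)\Big)\,.
\end{equation}
Since $\nu_\beta(a,2k)=2$ for all $a$ and $\beta$, we may replace the second arguments by the residues $\bar m_i\in[0,2k)$ of $m_i$ modulo $2k$. Number the points so that $\bar m_1\ge\bar m_2\ge\dots$, and choose the $t_i$ successively with $t_{i+1}-m_{i+1}=t_i+1$. Then the positive term of the point $i+1$ is at most the negative term of the point $i$. Hence
$$
\lambda_{\beta+1}-\lambda_\beta\le\nu_\beta(t_1-m_1,\,\bar m_1)\,.
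$$
The right hand side is nonnegative, and its sum over $\beta$ is $\bar m_1\le2k-1$. Going around $\mZ/k$ from a minimum of $\lambda$ to a maximum gives the required bound. $\blacksquare$

\begin{theorem}\label{thmult}
Let $(X,L)$ be a very general primitively polarized K3 surface of genus $g\ge2$. Then (\ref{exp}) holds for $L^k$ and the multiplicities $m_1,\dots,m_r$ whenever
\begin{equation}
\big|\,k^2(g-1)+2-M\,\big|\ \ge\ 3k^2\,.
\end{equation}
\end{theorem}

\pf
Use the family of Section 4.2 with the bundle $L^k$. By (\ref{push}), Lemma \ref{lspec} applies with $\ell=kg$ and $\ell'=kg-2k\ge0$. Put $h^0=k^2(g-1)+2$.

By Lemma \ref{lbal} the restriction is injective on $U_{kg}$ when
$$
M\ge k^2g+2k^2=h^0+3k^2-2\,,
$$
and it is surjective on $U_{kg-2k}$ when
$$
M\le k^2g-4k^2+2k=h^0-3k^2+2k-2\,.
$$
The hypothesis implies one of these inequalities. So the statement holds on $X_t$, and hence on a nonempty Zariski open subset of the moduli space. There are countably many choices of $k$ and of the multiplicities. $\blacksquare$

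\section{Abelian varieties}

Here we use the determinant which is elliptic in both positions and momenta.

\begin{theorem}\label{thab}
Let $(X,L)$ be a general polarized abelian variety of dimension $d\ge2$ and type $(1,\dots,1,M)$. A general union of punctual schemes of any prescribed types has maximal rank on $H^0(X,L)$. In particular, for general points and all multiplicities,
\begin{equation}
h^0\big(X,L\otimes I_{p_1}^{m_1}\cdots I_{p_r}^{m_r}\big)=\max\Big\{0,\ M-\sum_{i=1}^r\binom{m_i+d-1}{d}\Big\}\,.
\end{equation}
\end{theorem}

\pf
Take the elliptic case of (\ref{avg}) with $h=d-1$, $\Gamma=\mZ^h$ and $\epsilon_n=1$. Then
\begin{equation}
s_{\Xi_j}(z,y)=\sum_{\substack{v\in\mZ^d\\ v_d\equiv j\ ({\rm mod}\,M)}}e^{\pi\imath\,v^T\Omega v+2\pi\imath\,v\cdot(z,y)}\,,\qquad
\Omega=\begin{pmatrix}\tau\,1_h&\eta\\ \eta^T&\sigma/M\end{pmatrix}.
\end{equation}
Since $\eta$ is real, ${\rm Im}\,\Omega$ is positive definite. These $M$ functions are the standard basis of sections of a line bundle of type $(1,\dots,1,M)$ on
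$$
\mC^d\big/\big(\mZ^d+\Omega\,{\rm diag}(1,\dots,1,M)\,\mZ^d\big)\,.
$$
By Theorem \ref{thlead}, for $\tau=\imath T$ with $T$ large the hypothesis of Lemma \ref{ltype} holds on this variety. The hypothesis is a Zariski open condition, and the moduli space of polarized abelian varieties of a given type is irreducible \cite[Chapter 8]{BL}. $\blacksquare$

\section{Discussion}

\begin{itemize}
\item For $k\ge2$ we have not proved the De Volder--Laface conjecture when $|h^0(L^k)-M|<3k^2$. Both of its exceptional families lie in this range. The loss has two sources: the unequal degrees in (\ref{push}) and the unequal sizes $\lambda_\beta$. Reducing it seems to require another degeneration or a study of competing terms in (\ref{CB}).

\item Theorem \ref{thplane} treats the plane systems which have degree one on the cubic through nine of the points. The SHGH conjecture in general is not settled by this argument.

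\item For multiple points on the Atiyah surface our result holds for every $\tau$, while for other staircases it holds for general $\tau$. It would be interesting to know which other staircases have a product formula like (\ref{prod}).
\end{itemize}

\appendix
\renewcommand{\thesection}{Appendix \Alph{section}:}
\renewcommand{\theequation}{\Alph{section}.\arabic{equation}}

\section{Elliptic functions and the exponents}

We use
\begin{equation}
\vth(z)=\sum_{n\in\mZ+1/2}(-1)^{n-1/2}q^{n^2/2}e^{2\pi\imath nz}\,,\qquad \Delta(\tau)=q\prod_{n\ge1}(1-q^n)^{24}\,.
\end{equation}
The function $\vth$ has simple zeros exactly at $\mZ+\tau\mZ$, and $\wp+(\log\vth)''$ does not depend on $z$. The function $\wp'$ has a triple pole at the origin and simple zeros at the three half-periods. The form $\Delta$ has weight $12$ and no zeros in the upper half-plane.

Let us prove (\ref{sums}). The sequences $\gamma_1,\gamma_2,\dots$ are
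$$
0,\,0,\,1,\,1,\,3,\,3,\dots\quad(\Gamma=\mZ+\tfrac12)\,,\qquad\qquad 0,\,\tfrac12,\,\tfrac12,\,2,\,2,\,\tfrac92,\dots\quad(\Gamma=\mZ)\,.
$$
In the first one the value $\binom{i+1}2$ occupies the places $2i+1$ and $2i+2$. Hence
\begin{equation}
e_{\mZ+1/2}=\sum_{i=0}^{J-1}(2m-4i-1)\binom{i+1}2=4\binom{J+2}4-\big(2-(-1)^m\big)\binom{J+1}3=e\,.
\end{equation}
The second sequence minus the first is $0,\frac12,-\frac12,1,-1,\dots$. Its $s$-th partial sum is $0$ for odd $s$ and $s/4$ for even $s$. Summing over $s\le m$ gives $e_\mZ-e=\mu/2$.

Finally, write $m=2J$ (upper signs) or $m=2J-1$ (lower signs). Then $M=2J^2\pm J$ and $\mu=J(J\pm1)/2$, so that
\begin{equation}
\binom M2-3\mu=2J(J^2-1)(J\pm1)=12e\,.
\end{equation}

\section{The case of a double point}

For $m=2$, with a suitable order of the rows, the definition (\ref{Wm}) gives
\begin{equation}
W_2[f]=\det\begin{pmatrix}f&f'&f''\\ f'&f''&f'''\\ 0&f&2f'\end{pmatrix}=3ff'f''-f^2f'''-2f'^3=-f^3(\log f)'''\,.
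\end{equation}
Thus $W_2=\wp'\,\vth^3$, in agreement with (\ref{prod}). For $m=1,\dots,6$ the exponents $(e,\mu)$ are $(0,0)$, $(0,1)$, $(1,1)$, $(3,3)$, $(8,3)$, $(16,6)$.

\end{document}
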